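\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cl}{cl}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\bO}{\mathbb O}
\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
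\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tG}{\widetilde G}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\sub}{\subseteq}
\newcommand{\gen}[1]{\langle #1 \rangle}

\title[A structure theorem for pmp actions of oligomorphic groups]
{A structure theorem for probability measure-preserving actions of oligomorphic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A15, 60G09; Secondary 03C15}
\keywords{oligomorphic groups, exchangeability, Aldous--Hoover theorem, compact extensions}

\begin{document}

\begin{abstract}
We prove a structure theorem for the probability measure-preserving actions of a class of oligomorphic groups. The class contains all those with no algebraicity and weak elimination of imaginaries, the infinite-dimensional classical groups over finite fields, and the homeomorphism group of the Cantor set. Every action is a factor of a tower of extensions in which each conditional measure is the Haar measure on an orbit of a compact group. In the absence of algebraicity, $d$ steps suffice for a $d$-dimensional array, which gives a twisted form of the Aldous--Hoover theorem. We also show that the structure theorem fails for the automorphism group of an $\aleph_0$-categorical Hrushovski construction.
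\end{abstract}

\maketitle

\section{Introduction}

Exchangeability theory asks for a description of the families of random variables whose joint law is invariant under a given permutation group $G \leq \Sym(M)$ \cite{Ald85}. If the variables may be indexed by arbitrary finite tuples from $M$, this amounts to describing all continuous probability measure-preserving (\emph{pmp}) actions of $G$. For the full symmetric group, the answer is the theorem of Aldous and Hoover \cite{Ald81,Hoo}: every such action is a factor of an i.i.d.\ family indexed by the finite subsets of $M$. The natural general setting for the question is that of \emph{oligomorphic} groups, those with finitely many orbits on each $M^n$. Tsankov \cite{Ts24} proved that their non-singular actions are induced from pmp actions of open subgroups. He singled out the classification of pmp actions, under some general hypothesis on the group, as the remaining problem, and described it as out of reach. This is the problem that we address.

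Previous results are of three kinds. For one-dimensional arrays, de Finetti's theorem was extended by Jahel and Tsankov \cite{JT} to oligomorphic groups with no algebraicity and weak elimination of imaginaries, and further in \cite{Ts24}. In higher dimensions, Aldous--Hoover representations were obtained by Kallenberg for $\Aut(\mathbb Q, <)$ (see \cite{Kal05}) and by Ackerman \cite{Ack} and Crane and Towsner \cite{CT} under disjoint $n$-amalgamation for all $n$; Braunfeld, Jahel, and Marimon \cite{BJM} showed that for many other structures, invariant arrays of small dimension are exchangeable. Finally, building on \cite{CS}, Candela, Gonz\'alez-S\'anchez, and Szegedy \cite{CGS} described the affinely invariant processes indexed by $\mathbb F_2^{\omega}$ by means of nilspaces.

Independent variables cannot be the only ingredient of a general answer. A random linear functional on a vector space is one obstruction. Another, which involves no algebraicity, is a random graph in the switching class of the generic two-graph \cite{BJM}. However, these two measures have something in common with a product measure: each comes from the Haar measure of a compact group normalized by $G$. Our main theorem says that this construction, iterated, produces everything.

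By a \emph{$G$-set} we mean a countable set $S$ on which $G$ acts with open stabilizers. If $K$ is a compact metrizable group, then $G$ acts on $K^S$ by shift.

\begin{defn}\label{d:haar}
An extension $Y \to Z$ of pmp actions of $G$ is a \emph{Haar extension} if there are $K$ and $S$ as above, a continuous action of $K^S \rtimes G$ on a Polish space $E$, and a $G$-equivariant map $\psi \colon Y \to E$, which together with $Z$ generates $Y$, such that the conditional law of $\psi$ given $z \in Z$ is almost surely the invariant probability measure on an orbit of a closed subgroup $\Lambda_z \leq K^S$. If one can take $\Lambda_z = K^S$, we speak of a \emph{gauge extension over $S$}.

A \emph{Haar tower} is an action obtained from the one-point action by a countable, possibly transfinite, sequence of Haar extensions and inverse limits.
\end{defn}

Haar extensions need not be isometric: for instance, adding i.i.d.\ variables indexed by $S$ is a gauge extension.

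Our hypothesis on the group is, roughly, that all algebraicity is explained by equations. Let $M$ be a countably infinite homogeneous structure in a countable language, which may contain function symbols and constants, and let $G = \Aut(M)$. We write $A \leq M$ to indicate a \emph{finite} substructure, and $G_{(A)}$ and $G_A$ for its pointwise and setwise stabilizers. A \emph{homomorphism} will be a map that respects the functions and constants; it may disregard the relations. We say that $B, C \leq M$ are \emph{free over $A$} if $B \cap C = A$ and any two homomorphisms $B \to M$ and $C \to M$ that agree on $A$ extend to a homomorphism $\gen{B \cup C} \to M$. The relations between $B$ and $C$ are not restricted.

\begin{defn}\label{d:adm}
The structure $M$ is \emph{admissible} if $G$ is oligomorphic and:
\begin{enumerate}
\item[(A1)] for $A \leq B \leq M$, every homomorphism $A \to M$ extends to $B$;
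\item[(A2)] for $A \leq B, C \leq M$, there is $g \in G_{(A)}$ such that $gB$ and $C$ are free over $A$;
\item[(A3)] (weak elimination of imaginaries) for every open subgroup $V \leq G$, there is $A \leq M$ with $G_{(A)} \leq V \leq G_A$.
\end{enumerate}
\end{defn}

In a relational language, (A1) is vacuous and (A2) says that there is no algebraicity, so we recover the groups of \cite{JT}. Other admissible structures are the atomless Boolean algebra and the vector spaces over finite fields, with or without a classical form (see Section~\ref{s:ex}).

\begin{theorem}\label{t:main}
Let $M$ be an admissible structure. Then every pmp action of $\Aut(M)$ is a factor of a Haar tower.
\end{theorem}

By \cite{Ts24}, this also describes the non-singular actions (Corollary~\ref{c:ns}). To our knowledge, no description of all pmp actions was available for the homeomorphism group of the Cantor set, for the symplectic, orthogonal, and unitary groups, or for a general group in the class of \cite{JT}. The theorem does not say which compact groups occur for a particular $G$, and in this respect it is less explicit than \cite{CGS}. Without algebraicity, we can be more precise. Let $[M]^k$ denote the set of $k$-element subsets of $M$.

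\begin{theorem}\label{t:noalg}
Let $G \leq \Sym(M)$ be a closed oligomorphic group with no algebraicity and weak elimination of imaginaries. Then the ergodic pmp actions of $G$ are exactly the factors of the inverse limits of sequences
\[
\cdots \to Y_2 \to Y_1 \to Y_0 = \{\mathrm{pt}\},
\]
where $Y_k \to Y_{k-1}$ is a gauge extension over $[M]^k$. An ergodic invariant array indexed by $M^d$ is a factor of the term $Y_d$ of such a sequence.
\end{theorem}

The Aldous--Hoover representation is the case in which each step adds i.i.d.\ variables. For graphs, the theorem reads as follows.

\begin{cor}\label{c:graph}
Let $G$ be as in Theorem~\ref{t:noalg}. The ergodic $G$-invariant random graphs on $M$ are exactly the following. Take a compact metrizable group $K$ and measurable functions $W_{ab} \colon K^2 \to [0,1]$ for $a \neq b$, with $W_{ab}(s,t) = W_{ba}(t,s)$, such that for every $g \in G$, there is $v \in K^M$ with
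\begin{equation}\label{e:twist}
W_{ga,gb}(s v_a, t v_b) = W_{ab}(s,t) \quad \text{for all $a \neq b$ and a.e.\ $(s,t)$.}
\end{equation}
Choose independent Haar-distributed $u_a \in K$, and then join each pair $a,b$ independently with probability $W_{ab}(u_a, u_b)$.
\end{cor}

Our last result shows that Theorem~\ref{t:main} does not extend to all oligomorphic groups.

\begin{theorem}\label{t:counter}
There exist a closed oligomorphic group $G \leq \Sym(M)$ with weak elimination of imaginaries and an ergodic $G$-invariant measure on $\{1, \dots, 10\}^M$ that is not a factor of a Haar tower.
\end{theorem}

We do not know where exactly the dividing line lies. In particular, our results leave open the case of homogeneous trees.

The proof of Theorem~\ref{t:main} starts by writing $M$ as a generic retract $\rho \colon N \to M$ of a larger copy of itself. The group $L$ of automorphisms of $N$ that preserve each fiber of $\rho$ then plays the part of the group of translations in multiple recurrence theory. We decompose the action of $L$ in the manner of Furstenberg and Katznelson \cite{FK}, with Tsankov's classification of unitary representations \cite{Ts12} taking the place of commutativity. The variables that appear in this decomposition are canonical only up to a choice of orthonormal bases. Choosing the bases at random turns them into actions of $G$, and this is where gauge extensions come from. The same source of compactness was used for graphons by Lov\'asz and Szegedy \cite{LS}.

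Throughout, probability spaces are standard, actions are continuous, and Hilbert spaces are real. Equivariance is understood almost everywhere, for each group element separately. We identify an invariant $\sigma$-field $\cZ$ with the corresponding factor $Z$. For each Polish space $P$, we fix a Borel map $\chi \colon \Prob(P) \times \T \to P$ such that $\chi(\nu, \cdot)$ has law $\nu$ \cite[Lemma~3.22]{Kal02}.

\section{Generic retractions}

\subsection{Supports and unitary representations}

A permutation group is \emph{locally oligomorphic} if it acts oligomorphically on every finite union of orbits. We use the following consequence of \cite[Theorems 2.4 and 4.2]{Ts12}.

\begin{fact}\label{f:rep}
If $Q \leq \Sym(N)$ is closed and locally oligomorphic, then every continuous unitary or orthogonal representation of $Q$ embeds in $\ell^2(U)$ for some set $U$ on which $Q$ acts with open stabilizers.
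\end{fact}

Let $\cA$ be a $Q$-invariant, cofinal family of finite subsets of $N$, closed under intersections. We say that $Q$ \emph{has supports in $\cA$} if it is closed and locally oligomorphic and, for all $A, B \in \cA$, the group $Q_{(A)}$ has no finite orbit outside $A$ and $Q_{(A \cap B)} = \gen{Q_{(A)}, Q_{(B)}}$. The first part of the next lemma is essentially \cite[Proposition~3.2]{JT}.

\begin{lemma}\label{l:supp}
Suppose that $Q$ has supports in $\cA$. In a representation of $Q$, let $P_A$ be the projection onto the $Q_{(A)}$-fixed vectors.
\begin{enumerate}
\item $P_A P_B = P_{A \cap B}$ for all $A, B \in \cA$.
\item Let $A \in \cA$ and let $\xi$ be a vector. Suppose that for every $B \in \cA$ containing $A$, there is $q \in Q$ with $q\xi = \xi$ and $qB \cap B = A$. Then $\xi$ is fixed by $Q_{(A)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Fact~\ref{f:rep}, we may work in $\ell^2(U)$. For $u \in U$, the sets $A \in \cA$ with $Q_{(A)} \leq Q_u$ are closed under intersections, so there is a least one, $s(u)$. If $Q_{(A)} u$ is finite, then so is $Q_{(A)} s(u)$, whence $s(u) \sub A$ and $Q_{(A)}$ fixes $u$. Thus $P_A$ is multiplication by the indicator of $\{u : s(u) \sub A\}$, and (i) follows.

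(ii) Given $\varepsilon > 0$, by continuity there is $B \supseteq A$ with $\|P_B \xi - \xi\| < \varepsilon$. For $q$ as in the statement, also $\|P_{qB}\xi - \xi\| < \varepsilon$, and so $\|P_A \xi - \xi\| = \|P_B P_{qB} \xi - \xi\| < 2\varepsilon$.
\end{proof}

If $M$ is admissible, then $G$ has supports in the family of finite substructures. Indeed, (A2) rules out finite $G_{(A)}$-orbits outside $A$. Consequently, the substructure that (A3) attaches to $\gen{G_{(B)}, G_{(C)}}$ is contained in $B \cap C$.

\subsection{The retraction}

From now until the end of Section~\ref{s:noalg}, $M$ is admissible and $G = \Aut(M)$. Retractions of Fra\"iss\'e limits have been studied under similar hypotheses by Kubi\'s \cite{Kub}.

\begin{prop}\label{p:retr}
There are a structure $N \supseteq M$ isomorphic to $M$ and a homomorphism $\rho \colon N \to M$, equal to the identity on $M$, such that the following hold for the groups
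\[
\tG = \Aut(N), \qquad L = \{l \in \tG : \rho l = \rho\}, \qquad H = \{h \in \tG : \rho h = h \rho\}.
\]
\begin{enumerate}
\item If $A \leq B \leq N$ and $r \colon B \to M$ is a homomorphism that agrees with $\rho$ on $A$, then $r = \rho g|_B$ for some $g \in \tG_{(A)}$.
\item Every isomorphism $p$ between finite substructures of $N$ with $\rho p = \rho$ extends to an element of $L$.
\item $H$ normalizes $L$ and preserves $M$, and the restriction map $H \to G$ has dense image.
\item If $A \leq M$ and $A \leq B \leq N$, then $hB \cap B = A$ for some $h \in H_{(A)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the pairs $(A, r)$, where $A$ is in the age of $M$ and $r \colon A \to A$ is an idempotent homomorphism. They all contain $(\gen{\emptyset}, \mathrm{id})$. Two of them can be amalgamated disjointly over a third: place the underlying structures freely by (A2) and take the common extension of the two homomorphisms, which is idempotent because it is so on generators. Let $(N, \rho)$ be the Fra\"iss\'e limit. The pairs $(A, \mathrm{id})$ show that $\rho(N)$ has the extension property for the age of $M$, so we may identify $\rho(N)$ with $M$.

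Let $A \leq N$, let $B$ be an extension of $A$ in the age of $M$, and let $r \colon B \to M$ be a homomorphism extending $\rho|_A$. Put $C = \gen{A \cup r(B)} \leq N$, so that $\rho(C) = r(B) \sub C$. On an amalgam generated by copies of $B$ and $C$ that are free over $A$, the maps $r$ and $\rho|_C$ extend to an idempotent homomorphism. Embedding this pair in $(N, \rho)$ over $C$, we get an embedding $e \colon B \to N$ over $A$ with $\rho e = r$. By (A1), some $r$ always exists, so $N$ has the extension property and $N \cong M$. Item (i) now follows from the homogeneity of $N$.

For (ii), let $p$ have domain $A$ and let $A \leq B \leq N$. Extend $p$ to $g_0 \in \tG$ and apply (i) to $g_0A \leq g_0 B$ and $r = \rho g_0^{-1}$. Then $gg_0|_B$ extends $p$ and preserves $\rho$, and we conclude by back-and-forth. Finally, $H = \Aut(N, \rho)$ clearly normalizes $L$ and preserves $M$. The rest of (iii) follows from the homogeneity of $(N, \rho)$, and (iv) from disjoint amalgamation.
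\end{proof}

The next proposition says that naming the fibers of $\rho$ creates neither algebraicity nor imaginaries.

\begin{prop}\label{p:L}
If $A \leq B \leq N$, then $lB \cap B = A$ for some $l \in L_{(A)}$. Moreover, $L$ has supports in the family of finite substructures of $N$.
\end{prop}

\begin{proof}
The group $L$ is closed. By Proposition~\ref{p:retr}(ii), the $L$-orbit of a tuple is determined by its $\tG$-orbit and its image under $\rho$, so $L$ is locally oligomorphic.

Fix $A \leq B \leq N$. Let $O$ be the set of embeddings $B \to N$ that fix $A$ pointwise, and let $O_\rho = \{e \in O : \rho e = \rho|_B\}$. These are the orbits of the inclusion $i$ under $\tG_{(A)}$ and $L_{(A)}$. Call a finite tuple $(e_j)$ from $O$ \emph{balanced} if there is a homomorphism $r \colon \gen{\bigcup_j e_j B} \to M$ with $r e_j = \rho|_B$ for all $j$. By Proposition~\ref{p:retr}(i) and (ii), a tuple is balanced iff some element of $\tG_{(A)}$ carries it into $O_\rho$, and all of its images in $O_\rho$ are $L_{(A)}$-conjugate. Call a pair $(e, e')$ \emph{free} if $eB$ and $e'B$ are free over $A$. Free pairs exist by (A2) and are balanced, so there is one in $O_\rho$. This proves the first assertion, which implies that $L_{(A)}$ has no finite orbit outside $A$.

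Now suppose that $A = B \cap C$ and let $V = \gen{L_{(B)}, L_{(C)}}$. Define an $L_{(A)}$-invariant equivalence relation on $O_\rho$ by $li \sim l'i \iff lV = l'V$, for $l, l' \in L_{(A)}$. We must show that it has a single class. For $e, e' \in O$, write $e \approx e'$ if the pair is balanced and its images in $O_\rho$ are $\sim$-related. The relation $\approx$ is symmetric and $\tG_{(A)}$-invariant, agrees with $\sim$ on $O_\rho$, and is transitive on every balanced tuple.

First, the graph $(O, \approx)$ is connected. Indeed, take $l \in L_{(C)}$ such that $l\gen{B \cup C} \cap \gen{B \cup C} = C$. Then $lB \cap B = A$ and $li \sim i$. The stabilizer of the component of $i$ therefore contains $\gen{\tG_{(B)}, \tG_{(lB)}} = \tG_{(A)}$.

Second, some free pair is $\approx$-related. Take a path $e_0 \approx \dots \approx e_n$ with $(e_0, e_n)$ free. Using (A2), choose $e_0', \dots, e_n'$ successively so that $(e_j', e_{j+1}')$ is $\tG_{(A)}$-conjugate to $(e_j, e_{j+1})$, and $\gen{e_j'B \cup e_{j+1}'B}$ and $\gen{e_0'B \cup \dots \cup e_j'B}$ are free over $e_j'B$. Gluing homomorphisms along the path shows that $(e_0', \dots, e_n')$ is balanced, so $e_0' \approx e_n'$. It also yields a homomorphism $s$ with $se_j' = e_j$ for all $j$. Composing with $s$, we see that $(e_0', e_n')$ is free because $(e_0, e_n)$ is.

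Finally, let $e_0 \approx \dots \approx e_n$ be any path with both ends in $O_\rho$, and let $D = \gen{\bigcup_j e_jB}$. Choose $e \approx e_0$ such that $(e_0, e)$ is free, and $\gen{e_0B \cup eB}$ and $D$ are free over $e_0B$. Then every balanced subtuple of $(e_j)$ stays balanced when $e$ is added. Indeed, the witnessing homomorphism extends to $D$ by (A1), and the two freeness conditions allow us to combine it with $\rho e^{-1}$ on $eB$. The triples $(e_j, e_{j+1}, e)$ now give $e_j \approx e$ for all $j$ by induction, and the triple $(e_0, e_n, e)$ gives $e_0 \sim e_n$.
\end{proof}

\section{Relatively compact extensions}

\subsection{Fields of operators}

Let a group $Q$ act on $(\Omega, \mu)$, let $\cB$ be an invariant $\sigma$-field, and let $(\mu_b)$ be the disintegration of $\mu$ over $\cB$. We view the elements of $L^2(\Omega \times_\cB \Omega)$ as \emph{fields} $T = (T_b)$ of Hilbert--Schmidt operators on the spaces $L^2(\mu_b)$. We write $\ran T$ for the space of $u \in L^2(\Omega)$ that lie in the closed range of $T_b$ for almost every $b$. For positive fields, $\gen{T, U} = \int \|U_b^{1/2} T_b^{1/2}\|_{\mathrm{HS}}^2$, which vanishes iff $\ran T \perp \ran U$. Let $P$ be the projection onto the $Q$-invariant fields. As $PT$ is the element of least norm in the closed convex hull of $QT$, the map $P$ preserves positivity.

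The following is due to Furstenberg \cite{Fur} and Zimmer \cite{Zim}. See \cite[Theorem~B]{EHK} for arbitrary groups and non-ergodic actions.

\begin{fact}
The closed span of the ranges of the invariant positive fields is $L^2(\cK)$ for a $Q$-invariant $\sigma$-field $\cK \supseteq \cB$.
\end{fact}

This $\sigma$-field is the \emph{maximal $Q$-compact extension} of $\cB$. It contains the $Q$-invariant events.

\begin{lemma}\label{l:range}
\leavevmode
\begin{enumerate}
\item A bounded function $f$ is orthogonal to $L^2(\cK)$ iff $P(f \otimes f) = 0$.
\item If $T$ is a positive field with $\ran T \sub L^2(\cK)$, then $\ran T \sub \ran PT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $f \perp L^2(\cK)$ iff $\gen{U, f \otimes f} = 0$ for all invariant positive $U$, and $P(f \otimes f)$ is such a $U$.

(ii) Let $\Pi$ be the fiberwise projection onto the kernel of $PT$. If $U$ is invariant and positive, then $\gen{\Pi U \Pi, T} = \gen{\Pi U \Pi, PT} = 0$, that is, $U^{1/2} \Pi T^{1/2} = 0$. Thus $\Pi(\ran T) \perp L^2(\cK)$, and $\|\Pi u\|^2 = \gen{\Pi u, u} = 0$ for $u \in \ran T$.
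\end{proof}

\begin{lemma}\label{l:pair}
Suppose that $Q$ has supports in $\cA$, and let $\cK_A$ be the maximal $Q_{(A)}$-compact extension of $\cB$. Then $\cK_A$ and $\cK_B$ are independent over $\cK_{A \cap B}$ for all $A, B \in \cA$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the fiberwise projection onto $L^2(\cK_{A \cap B})^\perp$; it is $Q_{(A \cap B)}$-invariant. Let $U$ and $T$ be positive fields invariant under $Q_{(A)}$ and $Q_{(B)}$, respectively. By Lemma~\ref{l:supp}(i),
\[
\gen{\Pi U \Pi, T} = \gen{P_{A \cap B}(\Pi U \Pi), T} = \gen{\Pi (P_{A \cap B} U) \Pi, T} = 0.
\]
Hence $\Pi(\ran U) \perp \ran T$, and so $\Pi L^2(\cK_A) \perp L^2(\cK_B)$.
\end{proof}

Let now $(\cG_s : s \in S)$ be countably many $\sigma$-fields that contain $\cB$ and are independent over it, and let $f$ be bounded and $\bigvee_s \cG_s$-measurable. On almost every fiber, $f$ belongs to $L^2(\cG_s) \otimes L^2(\bigvee_{t \neq s} \cG_t)$, so it defines a Hilbert--Schmidt operator $F_s$ from the second factor to the first. The \emph{partial trace} $T_{s,f} = F_s F_s^*$ is a positive field with range in $L^2(\cG_s)$.

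\begin{lemma}\label{l:trace}
If $\cB \sub \cG_s' \sub \cG_s$ and $\ran T_{s,f} \sub L^2(\cG_s')$ for all $s$, then $f$ is $\bigvee_s \cG_s'$-measurable.
\end{lemma}

\begin{proof}
On almost every fiber, $f$ is fixed by the projection onto $L^2(\cG_s')$ acting in the $s$-th factor of $\bigotimes_s L^2(\cG_s)$. The product of these commuting projections is the projection onto $\bigotimes_s L^2(\cG_s')$.
\end{proof}

\subsection{Frames}

Let the compact group $\bO = \prod_{m,n \geq 1} O(n)$ act on the space $\bV = \prod_{m,n \geq 1} \mathbb R^n$. A \emph{frame} for a positive field $T$ is a measurable map $\varphi \colon \Omega \to \bV$ with the following property on almost every fiber. If $T_b$ has an $m$-th largest positive eigenvalue and its multiplicity is $n$, then the $(m,n)$-component of $\varphi$ is an orthonormal basis of the eigenspace; otherwise, that component is zero. Frames exist by the measurable Gram--Schmidt process, and two frames for $T$ differ by a $\cB$-measurable map into $\bO$. Every function in $\ran T$ is $\cB \vee \sigma(\varphi)$-measurable.

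The next lemma is a form of the Mackey--Zimmer theorem \cite{Zim}.

\begin{lemma}\label{l:mackey}
Let $\cC$ be a $Q$-invariant $\sigma$-field that contains the $Q$-invariant events. Let a compact metrizable group $\Gamma$ act continuously on a Polish space $E$, and let $\varphi \colon \Omega \to E$ satisfy $\varphi \circ q = \kappa_q \varphi$ for every $q \in Q$, where $\kappa_q \colon \Omega \to \Gamma$ is $\cC$-measurable. Then the conditional law of $\varphi$ given $\cC$ is almost surely the invariant measure on an orbit of a closed subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\nu \colon \Omega \to \Prob(E)$ be the conditional law. Then $\nu \circ q = \kappa_q \nu$, so the $\Gamma$-orbit of the pair $(\nu, \varphi)$ is a $Q$-invariant random variable with values in a Polish space. It is therefore constant on almost every fiber of $\cC$. This means that $\nu$ is almost surely concentrated on one orbit of its own stabilizer.
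\end{proof}

\section{The structure theorem}\label{s:main}

Fix a pmp action of $G$ on $X$ and let $N, \rho, \tG, L, H$ be as in Proposition~\ref{p:retr}. An isomorphism $\iota \colon N \to M$ turns $X$ into a $\tG$-space, which we call $\Omega$. For $A \leq N$, let $\cF_A$ be the $\sigma$-field of $\tG_{(A)}$-invariant events. By continuity, the $\cF_A$ generate the measure algebra of $\Omega$. Let
\[
\cX = \bigvee_{A \leq M} \cF_A.
\]
The group $G$ acts on $\cX$: on $\cF_A$, we let $g$ act as any element of $\tG$ that agrees with it on $A$. The same recipe applied to $\iota$ is an isomorphism from the measure algebra of $\Omega$ onto $\cX$, which shows that this action of $G$ is isomorphic to $X$. We identify the two. Note that $H$ acts on $\cX$ through the restriction map $H \to G$.

\begin{lemma}\label{l:inv}
\leavevmode
\begin{enumerate}
\item For $A \leq M$, an event is $L_{(A)}$-invariant iff it is $H_{(A)}$-invariant iff it belongs to $\cF_A$.
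\item If $\cB$ is an $H$-invariant $\sigma$-field, then $\cB \cap \cX$ is $G$-invariant, and $\cB$ and $\cX$ are independent over $\cB \cap \cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from Lemma~\ref{l:supp}(ii) for $\tG$, together with Propositions \ref{p:L} and \ref{p:retr}(iv). By (i), the conditional expectation $\E_\cB$ maps $L^2(\cF_A)$ into itself for $A \leq M$, so it maps $L^2(\cX)$ into $L^2(\cB \cap \cX)$. The invariance holds because $H$ has dense image in $G$.
\end{proof}

\subsection{Independence}

Let $\cB$ be a $\sigma$-field invariant under $L$ and $H$ that is not the whole measure algebra. For $B \leq N$, let $\cK_B$ be the maximal $L_{(B)}$-compact extension of $\cB$. It contains $\cF_B$ and increases with $B$, and $g\cK_B = \cK_{gB}$ for $g \in L \cup H$. For $A \leq M$, let
\[
\hK_A = \bigvee \{\cK_B : B \leq N, \ \rho(B) \sub A\}.
\]
The join is directed because $\rho$ is a homomorphism. Each $\hK_A$ is $L$-invariant, and $H$ permutes these $\sigma$-fields. Since they generate the measure algebra, there is a least $k$ such that $\hK_A \neq \cB$ for some $A$ of size $k$. Put
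\[
S = \{A \leq M : |A| = k\}, \qquad \cB' = \bigvee_{A \in S} \hK_A.
\]
Then $\cB' \supsetneq \cB$ is again invariant under $L$ and $H$.

\begin{prop}\label{p:indep}
The $\sigma$-fields $\hK_A$, $A \in S$, are independent over $\cB$.
\end{prop}

\begin{proof}
We show by induction on $n$ that any $n$ of them are independent. Let $n \geq 2$ and let $A_1, \dots, A_n \in S$ be distinct. Let $f_i$ be $\cK_{B_i}$-measurable, with $\rho(B_i) \sub A_i$ and $|f_i| \leq 1$, and suppose that $\E_\cB f_n = 0$. It suffices to show that $\E_\cB (f_1 f) = 0$, where $f = f_2 \cdots f_n$.

We have $\rho(B_1 \cap B_n) \sub A_1 \cap A_n$, so $\cK_{B_1 \cap B_n} = \cB$ by the minimality of $k$. By Proposition~\ref{p:L} and Lemma~\ref{l:pair}, $f_n \perp L^2(\cK_{B_1})$. For $l, l' \in L$, the function $lf_i \cdot l'f_i$ is $\hK_{A_i}$-measurable, so the induction hypothesis gives
\begin{align*}
\gen{l(f \otimes f), l'(f \otimes f)} &= \|\E_\cB (lf \cdot l'f)\|^2 = \Big\| \prod_{i \geq 2} \E_\cB (lf_i \cdot l'f_i) \Big\|^2 \\
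&\leq \|\E_\cB (lf_n \cdot l'f_n)\|^2 = \gen{l(f_n \otimes f_n), l'(f_n \otimes f_n)}.
\end{align*}
By Lemma~\ref{l:range}(i), there are convex combinations of $L_{(B_1)}$-translates of $f_n \otimes f_n$ of arbitrarily small norm. By the inequality, the same is true of $f \otimes f$. Hence $f \perp L^2(\cK_{B_1})$, and $\E_\cB(f_1 f) = 0$.
\end{proof}

\subsection{Descent}

The group $G$ does not act on $\cB$ or on $\cB'$. The next lemma converts information about these $\sigma$-fields into actions of $G$.

\begin{lemma}\label{l:descent}
Let $\cC$ be an $H$-invariant $\sigma$-field, let $\cZ = \cC \cap \cX$, and let $\cW$ be a $G$-invariant $\sigma$-field with $\cZ \sub \cW \sub \cX$. Let $I$ be a $G$-set and $\Gamma = \bO^I$. Suppose that $\varphi \colon \Omega \to \bV^I$ satisfies $\cW \sub \cC \vee \sigma(\varphi)$ and that for every $h \in H$, there is a $\cC$-measurable $\kappa_h \colon \Omega \to \Gamma$ with
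\begin{equation}\label{e:cocycle}
\varphi(h\omega) = \kappa_h(\omega)\, h\, \varphi(\omega).
\end{equation}
Then there are extensions $Y' \to Y \to Z$ of pmp actions of $G$ such that:
\begin{enumerate}
\item $Y \to Z$ is a gauge extension with group $\Gamma$;
\item $Y'$ is generated over $Y$ by an equivariant map $e \colon Y' \to \bV^I$, whose conditional laws given $Y$ are $\Gamma$-translates of conditional laws of $\varphi$ given $\cC$;
\item $W$ is a factor of $Y'$ over $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\sigma$-field $\cW$ is generated by a countable $G$-invariant set $D$ of events with open stabilizers. Their indicators define an $H$-equivariant map $\pi \colon \Omega \to 2^D$. Let $\Gamma$ act trivially on $2^D$. Then $\Gamma \rtimes G$ acts continuously on $\bV^I \times 2^D$ and on the Polish space $\mathcal P = \Prob(\bV^I \times 2^D)$. Let $\Phi \colon \Omega \to \mathcal P$ be the conditional law of $(\varphi, \pi)$ given $\cC$. By \eqref{e:cocycle}, $\Phi(h\omega) = \kappa_h(\omega) h \Phi(\omega)$.

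Give $\Gamma$ its Haar measure and define, for $(\omega, \gamma) \in \Omega \times \Gamma$,
\[
m = \gamma \Phi(\omega), \qquad e = \gamma \varphi(\omega), \qquad w = \pi(\omega).
\]
The joint law of $(m, e, w)$ is $\Gamma$-invariant. Applying $h \in H$ to $(m,e,w)$ amounts to the measure-preserving substitution
\[
(\omega, \gamma) \mapsto \big(h\omega, \ (h\gamma h^{-1}) \kappa_h(\omega)^{-1}\big).
\]
The law is thus invariant under a dense subgroup of $G$, and hence under $G$. Let $Y'$ be the resulting action and let $Y$ be the factor generated by $m$.

Given $\cC$ and $\gamma$, the conditional law of $(e, w)$ is $m$, so the same is true given $m$. Since $\cW \sub \cC \vee \sigma(\varphi)$, the measure $\Phi(\omega)$, and therefore also $m$, is almost surely carried by the graph of a function $\bV^I \to 2^D$. Hence $w$ is a function of $(m, e)$, which proves (ii).

The $\Gamma$-invariant events of $Y$ are generated by the orbit $o = \Gamma m = \Gamma \Phi(\omega)$. To prove (i) and (iii), it remains to see that $o$, as a function on $\Omega$, generates $\cZ$. It is a $\cC$-measurable, $H$-equivariant map to the Polish $G$-space $\mathcal P / \Gamma$. The functions with open stabilizer are dense in $L^2(\mathcal P/\Gamma)$, and by Lemma~\ref{l:inv}(i), their pullbacks are $\cX$-measurable. So $\sigma(o) \sub \cZ$. Conversely, a bounded $\cZ$-measurable function has the form $f \circ \pi$ and equals $\E_\cC (f \circ \pi) = \int f \, d\Phi(\omega)$, which depends only on $o$.
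\end{proof}

\subsection{The tower}

Let $\cB$, $k$, $S$, and $\cB'$ be as above, and put
\[
\cZ = \cB \cap \cX, \qquad \cZ^+ = \cZ \vee \bigvee_{A \in S} \cF_A, \qquad \cZ' = \cB' \cap \cX,
\]
so that $\cZ \sub \cZ^+ \sub \cZ'$.

\begin{prop}\label{p:step}
\leavevmode
\begin{enumerate}
\item $Z^+$ is a factor, over $Z$, of a gauge extension of $Z$.
\item $Z'$ is a factor, over $Z^+$, of a Haar extension of a gauge extension of $Z^+$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Proposition~\ref{p:indep} and Lemma~\ref{l:inv}(ii), the $\cF_A$, $A \in S$, are independent over $\cZ$. Let $\bar S$ be the set of enumerations $\bar a$ of the sets $A \in S$. As $G_{(A)}$ acts trivially on $\cF_A$, we can choose equivariantly real variables $\zeta_{\bar a}$ generating $\cF_A$. Let $\nu_{\bar a}(z)$ be the conditional law of $(\zeta_{\bar a \circ \sigma} : \sigma \in \Sym(k))$ given $\cZ$. Consider the gauge extension $Z \times (\T^2)^{\bar S}$, with coordinates $(s_{\bar a}, t_{\bar a}) \in [0,1)^2$. For each $A$, take the enumeration $\bar a$ with least $s_{\bar a}$ and set $(\zeta'_{\bar a \circ \sigma})_\sigma = \chi(\nu_{\bar a}(z), t_{\bar a})$. Then $(z, \zeta')$ is equivariant and has the law of $(z, \zeta)$.

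(ii) Let $\cC = \cB \vee \bigvee_{A \in S} \cF_A$. If $u$ and $v$ are bounded and measurable for $\cB$ and $\cZ^+$, respectively, then $\E_\cX(uv) = (\E_\cZ u) v$ by Lemma~\ref{l:inv}(ii). Hence $\cC \cap \cX = \cZ^+$.

Let $D$ be a countable $G$-invariant set of indicator functions with open stabilizers that generates $\cZ'$, and let $I = S \times D$. By Proposition~\ref{p:indep}, we can form the partial traces $T_{A,f}$, for $(A,f) \in I$, with respect to the family $(\hK_A)$. They satisfy $hT_{A,f} = T_{hA,hf}$ for $h \in H$.

We claim that $\ran T_{A,f} \sub L^2(\cK_A)$. Let $B \leq M$ be such that $f$ is $\cF_B$-measurable. As $L$ preserves every member of the family $(\hK_A)$, the field $T_{A,f}$ is $L_{(B)}$-invariant. So each $u \in \ran T_{A,f}$ is measurable for both $\cK_B$ and $\hK_A$. If $C \leq N$ and $\rho(C) \sub A$, then $B \cap C = \rho(B \cap C) \sub A$, and by Lemma~\ref{l:pair}, $\E_{\cK_C} u$ is $\cK_A$-measurable. These conditional expectations converge to $u$, which proves the claim.

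Let $\bar T_{A,f}$ be the projection of $T_{A,f}$ onto the $L_{(A)}$-invariant fields, let $\varphi_{A,f}$ be a frame for it, and let $\varphi = (\varphi_{A,f}) \colon \Omega \to \bV^I$. Each $\varphi_{A,f}$ is $\cK_A$-measurable. By the claim and Lemmas \ref{l:range}(ii) and \ref{l:trace}, $\cZ' \sub \cB \vee \sigma(\varphi)$. For $h \in H$, the map $\varphi_{hA,hf} \circ h$ is another frame for $\bar T_{A,f}$, so \eqref{e:cocycle} holds.

For $l \in L_{(A)}$, the map $\varphi_{A,f} \circ l$ is also a frame for $\bar T_{A,f}$. By Lemma~\ref{l:inv}(i), we can therefore apply Lemma~\ref{l:mackey} to $L_{(A)}$, the $\sigma$-field $\cB \vee \cF_A$, and the map $(\varphi_{A,f} : f \in D)$. The conditional law of this map is thus the invariant measure on an orbit of a closed subgroup of $\bO^D$. The $\cK_A$ are independent over $\cB$ and $\cF_A \sub \cK_A$, so the conditional law of $\varphi$ given $\cC$ is the product of these laws over $A \in S$. It is the invariant measure on an orbit of a closed subgroup of $\bO^I$, and so are its translates. We conclude by Lemma~\ref{l:descent} with $\cW = \cZ'$.
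\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\cB_0$ be trivial, let $\cB_{\alpha+1} = \cB_\alpha'$, and take joins at limit ordinals. By separability, $\cB_\lambda$ is the whole measure algebra for some countable $\lambda$. Put $\cZ_\alpha = \cB_\alpha \cap \cX$, so that $\cZ_\lambda = \cX$. By Lemma~\ref{l:inv}(ii) and martingale convergence, $\cZ_\alpha = \bigvee_{\beta < \alpha} \cZ_\beta$ for limit $\alpha$.

We construct an inverse system of Haar towers $Y_\alpha$ with compatible factor maps $Y_\alpha \to Z_\alpha$, taking inverse limits at limit stages. Note that if $U \to Z$ is a Haar (or gauge) extension and $Y \to Z$ is any extension, then $Y \times_Z U \to Y$ is again a Haar (or gauge) extension. Pulling back in this way the three extensions of Proposition~\ref{p:step}, one after the other, we pass from $Y_\alpha$ to $Y_{\alpha+1}$. Then $X$ is a factor of $Y_\lambda$.
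\end{proof}

\begin{cor}\label{c:ns}
Every non-singular action of $G$ on a standard measure space is a factor of a countable disjoint union of actions induced from Haar towers of groups $G_{(A)}$, $A \leq M$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{Ts24}, the action is a countable disjoint union of actions induced from pmp actions of open subgroups $V$. By (A3), $V$ contains some $G_{(A)}$ with finite index. Inducing from $G_{(A)}$ instead of $V$ gives a finite extension. Finally, $M$ remains admissible when the elements of $A$ are named by constants, so Theorem~\ref{t:main} applies to $G_{(A)}$.
\end{proof}

\section{Groups with no algebraicity}\label{s:noalg}

Let $G$ be as in Theorem~\ref{t:noalg} and let $X$ be ergodic. With a relation for each orbit on tuples, $M$ is admissible. It remains so if we adjoin a new point $\infty$ named by a constant. Apply Proposition~\ref{p:retr} to that structure, let $C = \rho^{-1}(\infty) \setminus \{\infty\}$, and drop $\infty$ from the notation again. The set $C$ is $H$-invariant and disjoint from $M$. By Proposition~\ref{p:retr}(i),
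\begin{equation}\label{e:generic}
\text{for finite $B \sub B' \sub N$, there is $g \in \tG_{(B)}$ with $g(B' \setminus B) \sub C$.}
\end{equation}
We keep $\Omega$, $\cF_B$, and $\cX$ from Section~\ref{s:main}. For finite $A \sub M$ and $k \geq 0$, let
\[
\cG_A = \bigvee_{\substack{B \sub A \cup C \\ B \text{ finite}}} \cF_B, \qquad
\cG_{<A} = \bigvee_{A' \subsetneq A} \cG_{A'}, \qquad
\cB_k = \bigvee_{|A| \leq k} \cG_A, \qquad \cZ_k = \cB_k \cap \cX.
\]
The $\cZ_k$ are factors of $X$ and $\cF_A \sub \cZ_{|A|}$. By Lemma~\ref{l:supp}(i) and ergodicity, $\cB_0$ is independent of $\cX$, so $\cZ_0$ is trivial. The next lemma is the familiar step from proofs of the Aldous--Hoover theorem (cf.\ \cite{Ald81,Kal05}).

\begin{lemma}\label{l:AH}
For non-empty $A$, the $\sigma$-fields $\cG_A$ and $\bigvee_{A' \not\supseteq A} \cG_{A'}$ are independent over $\cG_{<A}$. In particular, the $\cG_A$, $A \in [M]^k$, are independent over $\cB_{k-1}$.
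\end{lemma}

\begin{proof}
Let $f \in L^2(\cF_B)$, where $A \sub B \sub A \cup C$, and let $B_1, \dots, B_n \sub N$ be finite sets, none of which contains $A$. By \eqref{e:generic}, there is $g \in \tG_{(B)}$ with $gB_i \sub (A \cap B_i) \cup C$ for all $i$. Then
\[
\|\E_{\bigvee_i \cF_{B_i}} f\| = \|\E_{\bigvee_i \cF_{gB_i}} f\| \leq \|\E_{\cG_{<A}} f\|.
\]
So the projections of $f$ to $\bigvee_{A' \not\supseteq A} \cG_{A'}$ and to its subfield $\cG_{<A}$ have the same norm, and they coincide.
\end{proof}

\begin{prop}\label{p:gauge}
For $k \geq 1$, $Z_k$ is a factor, over $Z_{k-1}$, of a gauge extension of $Z_{k-1}$ over $[M]^k$.
\end{prop}

\begin{proof}
Let $\cB = \cB_{k-1}$ and $I = [M]^k$. Let $\{f_1, f_2, \dots\}$ be a $G$-invariant set of indicator functions with open stabilizers that generates $\cZ_k$. Form the partial traces $T_{A,f_i}$ with respect to the family $(\cG_A \vee \cB : A \in I)$.

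By Lemma~\ref{l:AH}, the Hilbert bundle of $\cG_A \vee \cB$ over $\cB$ is the pullback of that of $\cG_A$ over $\cG_{<A}$. We can thus take the conditional expectation $T^\circ_{A,i}$ of the operator $T_{A,f_i}$ given $\cG_{<A}$. This is a positive field in $L^2(\cG_A \times_{\cG_{<A}} \cG_A)$. By positivity, its kernel is almost surely contained in that of $T_{A,f_i}$. It is $H_{(B)}$-invariant if $A \sub B \sub M$ is finite and $f_i$ is $\cF_B$-measurable.

We claim that $T^\circ_{A,i}$ is $H_{(A)}$-invariant. By \eqref{e:generic}, the structure $A \cup C$ is isomorphic to $M$. The group $Q = \Aut(A \cup C)_{(A)}$ therefore has supports in the finite sets containing $A$. It acts on $\cG_A$, in the same way as $G$ acts on $\cX$, and it preserves $\cG_{<A}$. So it acts on $L^2(\cG_A \times_{\cG_{<A}} \cG_A)$, and $H_{(A)}$ acts there through restriction to $A \cup C$. By Proposition~\ref{p:retr}(iv), $H_{(B)}$ can move every finite subset of $C$ off itself. Lemma~\ref{l:supp}(ii) now shows that $T^\circ_{A,i}$ is $Q$-invariant, and the claim follows.

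Pick one $A$ from each orbit of $H$ on $I$. Let $T_A$ be the sum of the finitely many $H_A$-translates of $\sum_i 2^{-i} T^\circ_{A,i}$, viewed as a field over $\cB$, and put $T_{hA} = hT_A$. Then $\ran T_{A,f_i} \sub \ran T_A$ for all $A \in I$ and all $i$. Let $\varphi_A$ be a frame for $T_A$. The map $\varphi = (\varphi_A : A \in I)$ satisfies \eqref{e:cocycle}, its coordinates are independent over $\cB$, and $\cZ_k \sub \cB \vee \sigma(\varphi)$ by Lemma~\ref{l:trace}.

Apply Lemma~\ref{l:descent} with $\cC = \cB$ and $\cW = \cZ_k$. The conditional law of $e$ given $y \in Y$ is a product $\bigotimes_A \nu_A(y)$, so
\[
(y, t) \mapsto \big(y, (\chi(\nu_A(y), t_A))_{A \in I}\big)
\]
is a factor map $Y \times \T^I \to Y'$. And $Y \times \T^I$ is a gauge extension of $Z_{k-1}$ with group $(\bO \times \T)^I$.
\end{proof}

We also need an instance of the Mautner phenomenon. Let $Y \to Z$ be a gauge extension over $[M]^k$, so that $K^{[M]^k} \rtimes G$ acts on $Y$, and let $f \in L^2(Y)$ be $G_{(A)}$-invariant. If $\kappa \in K^{[M]^k}$ is supported on a single set not contained in $A$, then $g_n \kappa g_n^{-1} \to 1$ for suitable $g_n \in G_{(A)}$, and $\|\kappa f - f\| = \|g_n \kappa g_n^{-1} f - f\| \to 0$. Consequently,
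\begin{equation}\label{e:mautner}
\text{every $G_{(A)}$-invariant function on $Y$ is invariant under $K^{[M]^k \setminus [A]^k}$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:noalg}]
Pulling back the extensions of Proposition~\ref{p:gauge} as in the proof of Theorem~\ref{t:main}, we get a sequence $(Y_k)$ with compatible factor maps $Y_k \to Z_k$. The $\cZ_k$ generate $\cX$, and an array indexed by $M^d$ is $\cZ_d$-measurable. Conversely, by \eqref{e:mautner} with $A = \emptyset$, a $G$-invariant function on $Y_k$ comes from $Y_{k-1}$. So every $Y_k$ is ergodic, and so are the inverse limit and its factors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:graph}]
Condition \eqref{e:twist} makes the random graph invariant. It is ergodic because its restrictions to disjoint sets are independent and $G$ can move any finite set off itself.

Conversely, take an ergodic invariant random graph. By Lemmas \ref{l:AH} and \ref{l:inv}(ii), its edges are independent over $\cZ_1$. Let $p_{ab}$ be the conditional probability of the edge $ab$, lifted to $Y_1$. The space $Y_1$ is a single orbit $K^M y_0$, which is $G$-invariant because it is the support of the measure. By \eqref{e:mautner}, $p_{ab}(uy_0) = W_{ab}(u_a, u_b)$ for some function $W_{ab}$. Given $g \in G$, write $gy_0 = v'y_0$. The identity $p_{ga,gb} \circ g = p_{ab}$ then becomes \eqref{e:twist} with $v_a = v'_{ga}$.
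\end{proof}

\section{Examples and a counterexample}\label{s:ex}

\subsection{Admissible structures}

\begin{example}
Let $M$ be a vector space of countably infinite dimension over a finite field, possibly with a non-degenerate symplectic, hermitian, or quadratic form. We use function symbols for the linear operations and relations for the values of the form. Homomorphisms are linear maps, so (A1) holds, and any two subspaces are free over their intersection. Forms on $B$ and $C$ that agree on $A$ extend to $B \oplus_A C$, which gives (A2). For (A3), see \cite[Section~2.3]{CH}.
\end{example}

\begin{example}
Let $M$ be the countable atomless Boolean algebra, so that $G$ is the homeomorphism group of the Cantor set. A subalgebra of a finite Boolean algebra is a retract of it, which gives (A1). For (A2), take the amalgam whose set of atoms is the fiber product of the sets of atoms of $B$ and $C$ over that of $A$. Condition (A3) is a theorem of Truss \cite{Tru}.
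\end{example}

\begin{example}
Let $\varepsilon_{ab} = \pm 1$ be the signed adjacency matrix of the Rado graph, and let $G$ be the group of permutations that preserve the products $\varepsilon_{ab}\varepsilon_{bc}\varepsilon_{ca}$, the automorphism group of the generic two-graph. With $K = \{\pm 1\}$, the functions $W_{ab}(s,t) = (1 + st\varepsilon_{ab})/2$ satisfy \eqref{e:twist} and give the measure studied in \cite{BJM}. It is not exchangeable although $G$ is $2$-transitive, so the twist $v$ cannot be omitted from Corollary~\ref{c:graph}.
\end{example}

\subsection{A Hrushovski construction}

We turn to Theorem~\ref{t:counter}. Consider finite sets with a relation $R$ on ordered triples of distinct points, and let $\delta(A) = 3|A| - 5|R^A|$. This function is submodular. A subset $A$ of a structure is \emph{closed} if $\delta(A') > \delta(A)$ for every finite $A' \supsetneq A$. Let $M$ be Hrushovski's generic structure for the class defined by
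\[
\delta(B) \geq 3 + \tfrac12 \ln |B| \quad \text{for all non-empty subsets $B$,}
\]
and let $G = \Aut(M)$. We say that finite closed sets $B$ and $C$ are \emph{in free position over $A$} if $B \cap C = A$, the set $B \cup C$ is closed, and each triple of $R$ in it lies in $B$ or in $C$. We use the following standard properties (see \cite{Eva} and \cite[Section~5]{EGT}).
\begin{itemize}
\item $G$ is oligomorphic, and isomorphisms between finite closed sets extend to automorphisms.
\item Every finite set $A$ lies in a least closed set $\cl A$, which is finite and satisfies $\delta(\cl A) \leq \delta(A)$.
\item Every member of the class embeds in $M$ as a closed set. For finite closed $A \sub B, C$, some $g \in G_{(A)}$ puts $gB$ and $C$ in free position over $A$.
\end{itemize}
The empty set and the singletons are closed, so $G$ is transitive. A single triple of $R$ belongs to the class.

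\begin{lemma}\label{l:hrush}
$G$ has supports in the family of finite closed sets. In particular, it has weak elimination of imaginaries.
\end{lemma}

\begin{proof}
The third property rules out finite $G_{(A)}$-orbits outside a closed $A$. Let $B, C$ be finite and closed, $A = B \cap C$, and $V = \gen{G_{(B)}, G_{(C)}}$. Some $V$-translate of $B$ meets $B$ in $A$, as one sees by moving $\cl(B \cup C)$ off itself over $C$. Choose a $V$-translate $B'$ of $B$ for which $D = \cl(B \cup B')$ has maximal $\delta$. Since $G_{(B')} \leq V$, there is a $V$-translate $B''$ with $B' \cap B'' = A$ such that $D' = \cl(B' \cup B'')$ and $D$ are in free position over $B'$. Let $F = \cl(B \cup B'') \sub D \cup D'$. As $\cl(F \cup D') = D \cup D'$,
\begin{align*}
\delta(F) - \delta(F \cap D') &\geq \delta(F \cup D') - \delta(D') \geq \delta(D \cup D') - \delta(D') \\
&= \delta(D) - \delta(B') \geq \delta(F) - \delta(B'').
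\end{align*}
Since $B''$ is closed, $F \cap D' = B''$. So $F \cap D$ and $B''$ are in free position over $A$. As $B$ is closed in $F \cap D$, the same is true of $B$ and $B''$.

The elements $g \in G_{(A)}$ that put $B$ and $gB$ in free position over $A$ form one double coset of $G_{(B)}$, so they all lie in $V$. For arbitrary $g \in G_{(A)}$, choose $g' \in G_{(A)}$ with $g'B$ and $\cl(B \cup gB)$ in free position over $A$. Then $g'$ and $g^{-1}g'$ lie in $V$, so $g \in V$. The last assertion follows by considering the sets $s(u)$ from the proof of Lemma~\ref{l:supp}.
\end{proof}

By a theorem of Heinrich \cite{Hei}, there is a Latin square $(\Sigma, *)$ of order $10$ all of whose subsquares have order $1$ or $10$. A \emph{solution} on $A \sub M$ is a map $x \colon A \to \Sigma$ with $x_a * x_b = x_c$ whenever $(a,b,c) \in R^A$.

If $A$ is closed and $B \supsetneq A$ is finite, then $|R^B \setminus R^A| < \frac35 |B \setminus A|$, so some point of $B \setminus A$ lies in at most one triple of $B$. Removing such points one at a time shows that all solutions on $A$ have the same positive number of extensions to $B$. The uniform measures on the solutions on finite closed sets are therefore consistent, and they define an invariant random solution $x$ on $M$. (Such local distributions are known from the work of Benabbas, Georgiou, Magen, and Tulsiani \cite{BGMT} on constraint satisfaction.) The restrictions of $x$ to sets in free position over $\emptyset$ are independent, so $x$ is ergodic. The $x_a$ are uniform and, by Lemma~\ref{l:supp}(i), pairwise independent.

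We will use the following observation twice. Let $u, v, w$ be pairwise independent variables with values in a finite Latin square, with $u * v = w$. For $u_0$ in the support of $u$, we have $\mathbb P(v = v_0) = \mathbb P(w = u_0 * v_0)$ for all $v_0$, and symmetrically. Hence
\begin{equation}\label{e:latin}
\text{$u, v, w$ are uniform on their supports, which form a subsquare.}
\end{equation}

\begin{lemma}\label{l:normal}
Let $Y \to Z$ be a Haar extension, and let $\Lambda_z$ be the stabilizer in $K^S$ of the conditional law over $z$. Let $\cK$ be the maximal $V$-compact extension of $\cZ$ in $Y$, for a subgroup $V \leq G$. Then on almost every fiber, $\cK$ is $\Lambda_z$-invariant and consists of all events fixed by the kernel $\Delta_z$ of the action of $\Lambda_z$ on it.
\end{lemma}

\begin{proof}
The map $z \mapsto \Lambda_z$ is measurable and equivariant. So if $T$ is an invariant positive field, then so is its average $\int_{\Lambda_z} \lambda T_z \lambda^{-1} d\lambda$, whose range contains that of $T$. Thus, on almost every fiber, $L^2(\cK)$ is spanned by the eigenspaces, for positive eigenvalues, of countably many such averages. These are finite-dimensional representations of $\Lambda_z$ with common kernel $\Delta_z$. By the Peter--Weyl theorem, every irreducible representation of $\Lambda_z / \Delta_z$ occurs in a tensor product of them.

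Fix such a tensor product, by specifying finitely many of the averages and the ranks of the eigenvalues. In $L^2$ of the fiber, take the sum of the isotypic components of its irreducible constituents. This subspace is finite-dimensional because $\Lambda_z$ is transitive, and it depends measurably and $V$-equivariantly on $z$. The projection onto it, normalized by its rank, is an invariant positive field, so the subspace lies in $L^2(\cK)$. These subspaces span the $\Delta_z$-invariant functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Suppose that $x$ is a factor of a Haar tower $\Omega$. Consider the following property of a factor of $\Omega$: conditionally on it, $(x_a, x_b)$ is uniform on $\Sigma^2$ for all $a \neq b$. It holds for the trivial factor, passes to increasing joins, and fails for $\Omega$. So the tower contains a Haar extension $Y \to Z$ such that the property holds for $\cZ$ and fails for $\cY$.

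We first show that the conditional law of $x$ given $\cY$ has atoms with positive probability. On $\Omega \times_\cY \Omega$ there are two copies $x, x'$ of $x$. Given the invariant $\sigma$-field, the variables $(x_a, x_a')$ are identically distributed and, by Lemma~\ref{l:supp}(i), pairwise independent. Moreover, $x_a$ is conditionally uniform, because $x$ is ergodic. By \eqref{e:latin}, the conditional law of $(x_a, x_a')$ is uniform on a subquasigroup $U \sub \Sigma^2$ with full first projection. For $p, q \in \Sigma$, the sections $U_p, U_q, U_{p*q}$ form a subsquare of $\Sigma$, so $U$ is either $\Sigma^2$ or the graph of a function. If $U = \Sigma^2$ almost surely, then $(x_a, x_b, x_a', x_b')$ is uniform, so $\mathbb P(x_a = p, x_b = q \mid \cY)$ has variance zero, contrary to the choice of $\cY$. Hence $\mathbb P(x' = \sigma \circ x) > 0$ for some $\sigma \colon \Sigma \to \Sigma$, and there are atoms.

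We can therefore choose $\varepsilon > 0$, a finite closed $C$, and an element of $\Sigma^C$ so that, on a non-null event $O \in \cY$, exactly one atom of mass at least $\varepsilon$ extends this element. Take $O$ maximal and call the atom $y$. Then $O$ is $G_{(C)}$-invariant and $y$ is a $\cY$-measurable, $G_{(C)}$-equivariant solution on $O$. The event $O' = O \cap \{x = y\}$ is $G_{(C)}$-invariant and non-null.

Take $(a,b,c) \in R$ such that $\{a,b,c\}$ is closed and in free position with $C$ over $\emptyset$. Let $\cK$, $\cK_a$, $\cK_b$, $\cK_c$ be the maximal compact extensions of $\cZ$ in $Y$ for the pointwise stabilizers of the closed sets $C$, $C \cup \{a\}$, $C \cup \{b\}$, $C \cup \{c\}$. By Lemma~\ref{l:pair}, the last three are pairwise independent over $\cK$. We have $O \in \cK$, and $y_a, y_b, y_c$ are measurable for $\cK_a, \cK_b, \cK_c$, respectively. By \eqref{e:latin}, on almost every fiber of $\cK$ in $O$, the pair $(y_a, y_b)$ is either constant or uniform on $\Sigma^2$.

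It cannot be constant on almost all of these fibers. Indeed, let $f \colon \Sigma \to \{\pm 1\}$ have mean zero. By the choice of $\cZ$, the $G_{(C)}$-translates of $f(x_a) \otimes f(x_a)$ form an infinite orthogonal family in $L^2(\Omega \times_\cZ \Omega)$. By Lemma~\ref{l:range}(i), $f(x_a)$ is orthogonal to the maximal $G_{(C)}$-compact extension of $\cZ$ in $\Omega$. If $y_a$ were $\cK$-measurable, then $1_{O'} f(y_a)$ would be measurable for that extension. But its inner product with $f(x_a)$ is $\mathbb P(O') > 0$.

Fix a typical fiber of $\cK$ on which $(y_a, y_b)$ is uniform. Let $\Delta, \Delta_a, \Delta_b, \Delta_c$ be the normal subgroups of $\Lambda_z$ given by Lemma~\ref{l:normal}. The fiber is an orbit of $\Delta$, and $\Delta_b \leq \Delta$. So $\Delta_b$ acts on it, preserving the measure, the variable $y_b$, and the $\sigma$-fields $\cK_a$ and $\cK_c$. For $\gamma \in \Delta_b$,
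\[
y_c \circ \gamma = (y_a \circ \gamma) * y_b,
\]
and $y_b$ is determined by $y_a$ and $y_c$. Thus $y_c \circ \gamma$ is measurable for both $\cK_c$ and $\cK_a \vee \sigma(y_c)$. As $\cK_a$ and $\cK_c$ are independent on the fiber, $y_c \circ \gamma = \tau_\gamma(y_c)$ for a permutation $\tau_\gamma$ of $\Sigma$. Likewise, $y_a \circ \gamma = \sigma_\gamma(y_a)$. The pairs $(\sigma_\gamma, \tau_\gamma)$ form a finite group and satisfy
\[
\sigma_\gamma(u) * v = \tau_\gamma(u * v) \quad \text{for all } u, v \in \Sigma.
\]
The $\Delta_b$-invariant events lie in $\cK_b$ and are therefore independent of $y_c$, so the $\tau_\gamma$ act transitively on $\Sigma$. The group thus has even order and contains an involution $(\sigma, \tau)$, with $\tau \neq 1$ by the displayed identity. Choose $u, v, v'$ and $w \neq \tau w$ with $u * v = w$ and $u * v' = \tau w$. Then $\sigma u * v = \tau w$ and $\sigma u * v' = w$. This is a subsquare of order $2$, a contradiction.
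\end{proof}

\end{document}
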